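\documentclass[12pt,a4paper]{article}

\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[top=2cm, bottom=2.8cm, left=1.8cm, right=1.8cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thIntro}{Theorem}
\newtheorem{coroIntro}[thIntro]{Corollary}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\PB}{\mathrm{P}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Tw}{\mathrm{Tw}}
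\newcommand{\id}{\mathrm{id}}
\newcommand{\coev}{\mathrm{coev}}

\title{\bf Rigidity of quantum representations\\ without semisimplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Ocneanu rigidity, the vanishing of Davydov--Yetter (DY) cohomology, can fail for tensor categories which are not semisimple or not finite. We prove that a form of it survives for the braid group representations of every braided category with duals and finite-dimensional Hom spaces in characteristic $0$. In bounded dimension, the irreducible constituents of these representations are determined, up to finitely many choices, by the eigenvalues of the full twists. If these eigenvalues have modulus $1$, every constituent underlies a polarized complex variation of Hodge structure. It follows that no formal DY deformation of a braided finite tensor category changes the trace of any braid. We prove the corresponding statements for Lyubashenko's representations of mapping class groups, for all modular categories. The proofs use no vanishing theorem. They rest on the fact that duality is an antiholomorphic symmetry of configuration spaces which persists along the circle action of non-abelian Hodge theory.
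\end{abstract}

\tableofcontents

\section{Introduction}

The deformation theory of Davydov, Crane and Yetter \cite{Da,CY,Ye} varies the associator and the braiding of a linear monoidal category while the category and its tensor product stay fixed. For fusion categories in characteristic $0$ there is nothing to vary: DY cohomology vanishes, and only finitely many fusion categories have a given Grothendieck ring. This is Ocneanu rigidity \cite{ENO}.

\smallskip

Without semisimplicity the picture changes. Faitg, Gainutdinov and Schweigert \cite{FGS1} identified DY cohomology with relative Ext groups and found non-trivial infinitesimal associators, for instance for restricted and small quantum $\mathfrak{sl}_2$. Braidings can move in families too \cite{FGS2}, and so can finite tensor categories themselves \cite{EG}. A main reason for studying such deformations, going back to \cite{Ye}, is that a braided category produces representations of braid groups and a modular category produces representations of mapping class groups \cite{Ly}. The question of how non-semisimple topological data respond to a deformation is raised in the introduction of \cite{FGS2}. We study it in the following form:
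\begin{itemize}[itemsep=0em]
\item[(Q1)] On which continuous parameters can these quantum representations depend?
\item[(Q2)] Which consequences of Ocneanu rigidity remain true when DY cohomology does not vanish?
\end{itemize}

Let $k$ be an algebraically closed field of characteristic $0$. Let $\cC$ be a $k$-linear braided monoidal category with finite-dimensional Hom spaces, and let $X \in \cC$ have a dual $X^\vee$. We do not assume that $\cC$ is semisimple, finite or abelian. A {\em constituent} of $X^{\otimes n}$ is an irreducible representation of the braid group $\Br_n$ which factors through the image of $k[\Br_n] \to \End(X^{\otimes n})$. All composition factors of $\Hom(Y,X^{\otimes n})$, for any $Y$, are constituents. Put
\[ \Tw_n(X) = \bigl\{ \text{eigenvalues of the full twist braid in } \End\bigl(X^{\otimes a} \otimes (X^\vee)^{\otimes b}\bigr), \ 0 \le a,b \le n \bigr\}. \]
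This is a finite subset of $k^\times$. For a quantum group it consists of powers of $q$, and is read off from the Casimir element. Our answer to (Q1) is that the constituents have no other continuous parameter.

\begin{thIntro}\label{th1}
1. Every eigenvalue of every braid $\beta \in \Br_n$ in $\End(X^{\otimes n})$ is algebraic over the field $\Q(\Tw_n(X))$.
\\2. Fix integers $n,w$ and a finite set $E \subset k^\times$. As $(\cC,X)$ runs over all pairs with $\dim\End(X^{\otimes n}) \le w$ and $\Tw_n(X) \subset E$, only finitely many representations of $\Br_n$ occur as constituents of $X^{\otimes n}$.
\end{thIntro}

This is deduced from a structural result, which is our answer to (Q2). We write $\Q^{\mathrm{cm}}$ for the union of all CM number fields.

\begin{thIntro}\label{th2}
Let $k = \C$ and assume that the elements of $\Tw_n(X)$ have modulus $1$. Then every constituent of $X^{\otimes n}$ underlies a polarized complex variation of Hodge structure on the configuration space of $n$ points in $\C$. In particular it preserves a non-degenerate Hermitian form. If $\Tw_n(X)$ consists of roots of unity, its character takes values in $\Q^{\mathrm{cm}}$.
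\end{thIntro}

By Etingof's version of Vafa's theorem \cite{Et}, the last assumption holds in every braided finite tensor category. Suppose now that $\cC$ is modular, by which we mean finite, ribbon and factorizable, and let $\cL = \int^X X^\vee \otimes X$. The mapping class group $\Mod_{g,1}$ of a genus $g$ surface with one boundary circle has a projective representation $\rho$ on $\Hom(Y,\cL^{\otimes g})$ \cite{Ly}. Hence it has a linear representation $\End(\rho)$.

\begin{thIntro}\label{th3}
Let $\cC$ be a modular category over $\C$ and $g \ge 1$. Every composition factor of $\End(\rho)$ underlies a polarized complex variation of Hodge structure on the moduli space of genus $g$ curves with a non-zero tangent vector, and its character takes values in $\Q^{\mathrm{cm}}$. If $\cC$ is anomaly-free, the same holds for $\rho$ itself.
\end{thIntro}

For deformations we obtain:

\begin{coroIntro}\label{co4}
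Let $\cC_h$ be a DY deformation over $k[[h]]$ of the braided category $\cC$.
\begin{enumerate}[itemsep=0em,topsep=.3em]
\item If $\Tw_n(X)$ does not depend on $h$, neither does the character of $\Br_n$ on $\Hom(Y,X^{\otimes n})$.
\item If $\cC$ is a finite tensor category, none of these characters depends on $h$.
\item If $\cC$ is modular and $\cC_h$ is a ribbon deformation, the character of $\Mod_{g,1}$ on $\End(\rho)$ does not depend on $h$.
\end{enumerate}
\end{coroIntro}

So a deformation of a braided finite tensor category can only change the way in which fixed irreducible representations are glued together. Corollary \ref{coCenter} gives a version for finite tensor categories without braiding.

\smallskip

The closest earlier work is due to Godfard. For modular and braided {\em fusion} categories he proved that the quantum representations are semisimple \cite{Go2} and carry Hodge structures \cite{Go1}, following work of Deroin and Eynard \cite{DE}. The idea of letting non-abelian Hodge theory act on all conformal blocks at once comes from these papers. There it produces a deformation of the category, which is then trivial by Ocneanu rigidity. That last step is unavailable in our setting. For particular categories, such as those attached to quantum groups, Hodge structures come from explicit homological models, see e.g.\ \cite{SV}.

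\smallskip

Let us explain what replaces Ocneanu rigidity. The space $\End(X^{\otimes n}) \cong \Hom(\mathbf{1}, X^{\otimes n} \otimes (X^\vee)^{\otimes n})$ is a representation of the pure braid group on $2n$ strands. Up to a framing correction, the identity of $X^{\otimes n}$ is fixed by all braids which preserve a system of $n$ nested cups. These braids form the pure Hilden group, which has two features.
\begin{itemize}[itemsep=0em]
\item It is generated by loops near the divisors where the two ends of a cup collide. This description is algebro-geometric, so an invariant vector can be followed along Simpson's circle action $V \mapsto V_t$.
\item It contains every pair formed by a pure braid on $n$ strands and its mirror image. Mirror reflection is antiholomorphic, so it reverses the circle action.
\end{itemize}
Comparing the two gives $V_t \cong V_{1/t}$, which forces $V$ to be a fixed point, that is, a variation of Hodge structure. Since our representations are not semisimple, the first item needs Mochizuki's mixed twistor modules \cite{Mo2}. This is the one deep external input, and Theorem \ref{thMochizuki} states what we use. Arbitrary eigenvalues are then reduced to roots of unity with the help of the absolute Galois group of $\Q$, by a device similar to that of Esnault and Kerz \cite{EK}.

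\smallskip

Our results have two limitations. They concern characters and not the categories themselves; in particular we do not decide whether non-semisimple modular categories can occur in non-trivial continuous families. They also concern deformations to all orders, and say nothing about obstructed first-order ones.

\smallskip

Section \ref{secTwistor} recalls the circle action and constructs the universal extensions that we need. Section \ref{secDoubled} contains the main arguments, phrased in terms of braid groups only. Theorems \ref{th1} and \ref{th2} and their consequences for deformations are derived in \S\ref{secCategories}, and mapping class groups are treated in \S\ref{secMCG}. The examples of \S\ref{secExamples} illustrate the hypotheses and the conclusions.

\section{Twistor deformations of local systems}\label{secTwistor}

In this section $M$ is a smooth connected quasi-projective complex variety. We identify local systems on $M$ with finite-dimensional complex representations of $\pi_1(M)$.

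\subsection{The circle action}

A local system is {\em unitary at infinity} if its monodromies around the boundary components of a normal crossing compactification have eigenvalues of modulus $1$. They need not be diagonalizable. The condition does not depend on the compactification and is stable under pullback.

Let $V$ be semisimple and unitary at infinity. By the theorem of Corlette, Jost--Zuo and Mochizuki \cite[Part 5]{Mo1}, $V$ has a tame purely imaginary pluri-harmonic metric, unique up to flat automorphisms. The flat connection decomposes as $\nabla + \theta + \theta^\dagger$, where $\nabla$ is unitary and the Higgs field $\theta$ has type $(1,0)$. Our assumption at infinity means that the residues of $\theta$ are nilpotent. The connections
\[ \nabla + t^{-1}\theta + t\,\theta^\dagger \qquad (t \in \C^\times) \]
are flat and define local systems $V_t$ whose monodromy matrices are holomorphic in $t$. For $t \in U(1)$ the original metric is again tame, purely imaginary and pluri-harmonic for $V_t$. Hence $V \mapsto V_t$ is an action of $U(1)$ on the isomorphism classes of semisimple local systems which are unitary at infinity. It preserves irreducibility. It commutes with direct sums, tensor products, duals, algebraic pullbacks and finite \'etale direct images. An antiholomorphic involution $\kappa$ of $M$ which comes from a real structure exchanges the types $(1,0)$ and $(0,1)$, so that
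\begin{equation}\label{eqReverse}
(\kappa^*V)_t \cong \kappa^*(V_{1/t}).
\end{equation}

We call $V$ {\em fixed} if $V_t \cong V$ for all $t \in U(1)$. By Simpson's criterion \cite[\S 4]{Si1}, a fixed local system underlies a polarized complex variation of Hodge structure. The proof is the same in the tame case: by uniqueness of the metric, an isomorphism $V \cong V_t$ can be chosen unitary, and for $t$ of infinite order its eigenspaces give the Hodge decomposition.

\begin{lemma}\label{lemFixed}
1. Direct summands, duals and tensor products of fixed local systems are fixed.
\\2. A semisimple local system is fixed if and only if its pullback to a finite \'etale cover is fixed.
\\3. If the conjugates of $V$ by all automorphisms of the field $\C$ are fixed, the character $\chi$ of $V$ takes values in $\Q^{\mathrm{cm}}$.
\end{lemma}
\begin{proof}
1. The group $U(1)$ permutes the finitely many classes of irreducible summands, and it has no non-trivial finite quotient. The rest is clear.
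\\2. $V$ is a summand of the direct image of its pullback.
\\3. The metric is a flat sesquilinear pairing between $V$ and $V_{-1}$. So if $V$ is fixed, $\chi(\gamma^{-1})$ is the complex conjugate of $\chi(\gamma)$. By assumption, all $\mathrm{Aut}(\C)$-conjugates of $\chi(\gamma) + \chi(\gamma^{-1})$ are then real, and all those of $\chi(\gamma) - \chi(\gamma^{-1})$ are imaginary. Hence $\chi(\gamma) = a + b\sqrt{-1}$ where $a,b$ are totally real algebraic numbers.
\end{proof}

\subsection{Mixed twistor modules}

The circle action extends to constructible sheaves through the theory of twistor modules, initiated by Simpson \cite{Si2} and developed by Sabbah \cite{Sa} and Mochizuki \cite{Mo1,Mo2}. All sheaf operations below are derived.

\begin{theorem}[Mochizuki]\label{thMochizuki}
For every smooth quasi-projective variety $M$ there is an abelian category $\mathsf{T}(M)$, and for every $t \in U(1)$ a triangulated realization functor
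\[ D^b\,\mathsf{T}(M) \to D^b_c(M,\C), \qquad \mathsf{F} \mapsto \mathsf{F}_t \]
which restricts to an exact faithful functor from $\mathsf{T}(M)$ to perverse sheaves. They have the following properties.
\begin{enumerate}[itemsep=0em,topsep=.3em]
\item The operations $f^*$, $f_*$, $\otimes$, $\mathcal{H}om$ and nearby cycles lift to the categories $D^b\,\mathsf{T}$, together with their usual adjunctions, compatibly with every realization.
\item $\mathsf{T}(\mathrm{pt})$ is the category of mixed twistor structures. In particular $\dim \mathsf{F}_t$ is independent of $t$ for $\mathsf{F} \in \mathsf{T}(\mathrm{pt})$.
\item Call $\mathsf{F}$ {\em smooth} if $\mathsf{F}_1$ is a local system placed in degree $0$. Then every $\mathsf{F}_t$ is a local system which is unitary at infinity. If $V^1, \ldots, V^m$ are the composition factors of $\mathsf{F}_1$, then $V^1_t, \ldots, V^m_t$ are those of $\mathsf{F}_t$.
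\item For every irreducible $V$ which is unitary at infinity there is a smooth $\mathsf{V}$ with $\mathsf{V}_t \cong V_t$ for all $t$.
\end{enumerate}
\end{theorem}

Let us relate this formulation to the references. The operations on algebraic mixed twistor $\mathcal{D}$-modules are constructed in \cite[Chap.\,14]{Mo2}. Consider the regular objects which are purely imaginary, the class used in \cite{Mo1}. It is stable under the operations, and on it they commute with specialization at the twistor parameter $\lambda = 1$ followed by the de Rham functor. This is $\mathsf{F} \mapsto \mathsf{F}_1$. The rotations $\lambda \mapsto t\lambda$ act on the whole theory by transport of structure. We take for $\mathsf{T}(M)$ the regular objects all of whose rotations are purely imaginary, that is, those with KMS spectrum in $\mathbb{R} \times \{0\}$. Then $\mathsf{F}_t$ is the realization of the rotated object. Item 4 is the correspondence between tame harmonic bundles and regular pure twistor $\mathcal{D}$-modules \cite[Part 4]{Mo1}. Item 3 is the same correspondence applied to the graded pieces of the weight filtration.

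\subsection{Universal extensions}

A local system which is not semisimple need not lift to $\mathsf{T}(M)$. We show that the universal ones do. The construction is modelled on its Hodge-theoretic counterpart \cite{HZ,DAE}.

Fix $x \in M$ and put $\Gamma = \pi_1(M,x)$. Let $S^1, \ldots, S^r$ be pairwise non-isomorphic irreducible local systems which are unitary at infinity. Let $I_t \subset \C[\Gamma]$ be the annihilator of $\bigoplus_j S^j_t$. Let $\mathbb{F}$ be the space of all functions on $\Gamma$, with the action by right translations, and put
\[ \mathcal{O}_{m,t} = \bigl(\C[\Gamma]/I_t^m\bigr)^* \subset \mathbb{F}. \]
Then $\mathcal{O}_{m+1,t}/\mathcal{O}_{m,t}$ is the sum of all submodules of $\mathbb{F}/\mathcal{O}_{m,t}$ isomorphic to one of the $S^j_t$.

\begin{proposition}\label{propUniversal}
For every $m \ge 0$ there is a smooth object $\mathsf{O}_m$ whose realization at each $t \in U(1)$ is $\mathcal{O}_{m,t}$.
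\end{proposition}
\begin{proof}
Let $\delta$ denote the skyscraper sheaf at $x$, and also its lift to $\mathsf{T}(M)$. Evaluation at $1 \in \Gamma$ is a morphism of sheaves $\mathbb{F} \to \delta$. For a local system $L$ it induces an isomorphism $\Hom(L,\mathbb{F}[i]) \to \Hom(L,\delta[i])$ for $i \le 1$. Indeed both sides are $L_x^*$ for $i=0$, and both vanish for $i=1$ because the universal cover of $M$ is simply connected. Let $Q_t$ be the cone of $\mathcal{O}_{m,t} \to \delta$. By the five lemma,
\begin{equation}\label{eqCone}
\Hom(L,Q_t) \cong \Hom_\Gamma(L,\mathbb{F}/\mathcal{O}_{m,t}), \qquad \Hom(L,Q_t[i]) = 0 \quad \text{for } i<0.
\end{equation}

We construct by induction a morphism $\mathsf{O}_m \to \delta$ which realizes $\mathcal{O}_{m,t} \to \delta$ for every $t$. Start with $\mathsf{O}_0 = 0$. Let $\mathsf{Q}$ be the cone of $\mathsf{O}_m \to \delta$, let $\mathsf{S}^j$ lift $S^j$, and let $a : M \to \mathrm{pt}$. By \eqref{eqCone} the complex $a_*\mathcal{H}om(\mathsf{S}^j,\mathsf{Q})$ has no cohomology in negative degrees, so its cohomology $\mathsf{N}^j$ in degree $0$ maps to it. By adjunction we get a morphism
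\[ \mathsf{G} = \bigoplus_j \mathsf{S}^j \otimes a^*\mathsf{N}^j \longrightarrow \mathsf{Q}. \]
Under \eqref{eqCone}, its realization is the inclusion of $\mathcal{O}_{m+1,t}/\mathcal{O}_{m,t}$ into $\mathbb{F}/\mathcal{O}_{m,t}$. Complete it to a morphism of triangles
\[ (\mathsf{O}_m \to \mathsf{O}_{m+1} \to \mathsf{G}) \longrightarrow (\mathsf{O}_m \to \delta \to \mathsf{Q}) \]
which is the identity on $\mathsf{O}_m$. The object $\mathsf{O}_{m+1}$ is smooth. The map $(\mathsf{O}_{m+1})_t \to \delta$ lifts uniquely to $\mathbb{F}$, and the lift extends the inclusion of $\mathcal{O}_{m,t}$. Since $\Hom(\mathcal{O}_{m,t},Q_t[-1]) = 0$, the third component of our morphism of triangles is determined by the first two. So the induced map $\mathsf{G}_t \to \mathbb{F}/\mathcal{O}_{m,t}$ is the above inclusion. Hence $(\mathsf{O}_{m+1})_t$ maps isomorphically onto $\mathcal{O}_{m+1,t}$.
\end{proof}

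\section{Doubled representations of pure braid groups}\label{secDoubled}

\subsection{The Hilden subgroup}

Let $\Conf_m \subset \C^m$ be the space of $m$ distinct ordered points, and let $\PB_m$ be its fundamental group, based at a configuration on the real line. For $J \subset \{1, \ldots, m\}$ with $|J| \ge 2$ let $\tau_J \in \PB_m$ be the full twist of the strands in $J$, which is well defined up to conjugation. The boundary divisors of the usual compactification of $\Conf_m$ have monodromies $\tau_J^{\pm 1}$ or $1$. So a representation is unitary at infinity exactly when the eigenvalues of all $\tau_J$ have modulus $1$.

Juxtaposition embeds $\PB_n \times \PB_n$ in $\PB_{2n}$. Let $\beta \mapsto \bar\beta$ be the mirror automorphism of $\PB_n$, induced by $\sigma_i \mapsto \sigma_{n-i}^{-1}$. It comes from the antiholomorphic involution
\[ \kappa(z_1, \ldots, z_n) = (-\bar z_n, \ldots, -\bar z_1) \]
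of $\Conf_n$. For a representation $V$ of $\PB_n$ put $V^\sharp = \kappa^*V^*$.

For $1 \le j \le n$ put $j' = 2n+1-j$, and join the $j$-th and $j'$-th points of the base configuration by a semicircle in the upper half-plane. Let $K_j \subset \PB_{2n}$ consist of the following motions: shrink the $j$-th semicircle to a short segment, move and rotate this segment among the other $2n-2$ points, which stay fixed, and expand it again. Thus $K_j$ is the product of a free group, made of the motions without rotation, and of the cyclic group generated by the twist $\tau_{\{j,j'\}}$. Put
\[ H = \langle K_1, \ldots, K_n \rangle \subset \PB_{2n}. \]
Pushing the semicircles off the plane gives the tangle made of $n$ nested cups. By Hilden's theorem \cite{Hi}, in its version for pure braids \cite{Ta,BH}, $H$ is the group of all pure braids which preserve this unframed tangle up to isotopy. Since a braid can be slid along the cups,
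\begin{equation}\label{eqDiagonal}
(\beta,\bar\beta) \in H \qquad \text{for all } \beta \in \PB_n.
\end{equation}

\begin{definition}
A {\em doubling} is a finite-dimensional representation $W$ of $\PB_{2n}$ together with a vector $v \in W^H$. An irreducible representation of $\PB_n$ is {\em doubled} by $(W,v)$ if it is a composition factor of the module generated by $v$ under $\PB_n = \PB_n \times 1$.
\end{definition}

\subsection{Behaviour along the circle action}

\begin{lemma}\label{lemHilden}
If $\mathsf{W}$ is a smooth object on $\Conf_{2n}$, then $\dim (\mathsf{W}_t)^H$ is independent of $t \in U(1)$.
\end{lemma}
\begin{proof}
Let $Y \subset \C^{2n}$ be the open set where only the collisions $z_j = z_{j'}$ are allowed, and let $\iota : \Conf_{2n} \to Y$ be the inclusion. The complement of $\Conf_{2n}$ is a normal crossing divisor with $n$ components. Shrinking all the semicircles leads to a point $y$ lying on all of them. The local fundamental group at $y$ is the group $T \cong \Z^n$ generated by the $\tau_{\{j,j'\}}$. Hence $\mathsf{N} = H^0(y^*\iota_*\mathsf{W})$ has realizations $(\mathsf{W}_t)^T$.

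Let $u_j : D_j \to Y$ be the inclusion of the locus where $z_j = z_{j'}$ is the only collision. Let $p_j : D_j \to \Conf_{2n-2}$ forget the double point; this is a locally trivial fibration. Put $\mathsf{G}_j = u_j^*\iota_*\mathsf{W}$. Both sides of the adjunction morphism $p_j^*p_{j*}\mathsf{G}_j \to \mathsf{G}_j$ have realizations in non-negative degrees. In degree $0$ it realizes the inclusion of local systems with fibres $(\mathsf{W}_t)^{K_j} \subset (\mathsf{W}_t)^{\tau_{\{j,j'\}}}$. Consider the following morphisms in $\mathsf{T}(\mathrm{pt})$:
\[ \mathsf{N} \longrightarrow H^0(y^*u_{j*}\mathsf{G}_j) \longleftarrow H^0(y^*u_{j*}p_j^*p_{j*}\mathsf{G}_j). \]
The first realizes the identity of $(\mathsf{W}_t)^T$, so it is an isomorphism. The second realizes the inclusion of $(\mathsf{W}_t)^T \cap (\mathsf{W}_t)^{K_j}$, so it defines a subobject of $\mathsf{N}$. The intersection of these $n$ subobjects has realizations $(\mathsf{W}_t)^H$. We conclude by item 2 of Theorem \ref{thMochizuki}.
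\end{proof}

\begin{lemma}\label{lemRestriction}
Let $S$ be an irreducible representation of $\PB_{2n}$ which is unitary at infinity. If the composition factors of its restriction to $\PB_n \times \PB_n$ are the $A^i \boxtimes B^i$, then for $t \in U(1)$ those of the restriction of $S_t$ are the $A^i_t \boxtimes B^i_t$.
\end{lemma}
\begin{proof}
Let $Y' \subset \Conf_n \times \Conf_n \times \C$ be the set of $(x,y,s)$ such that $sx_a \ne 1 + sy_b$ for all $a,b$. On the locus $s \neq 0$ we have the map $(x,y,s) \mapsto (sx, 1+sy)$ to $\Conf_{2n}$. Pull back a lift of $S$ along this map and take nearby cycles for the function $s$. This gives a smooth object on $\Conf_n \times \Conf_n$ whose realization at $t$ is the restriction of $S_t$. Now apply item 3 of Theorem \ref{thMochizuki}.
\end{proof}

\subsection{The reflection argument}

\begin{theorem}\label{thReflection}
Let $(W,v)$ be a doubling over $\C$ with $W$ unitary at infinity. Then every irreducible representation $V$ doubled by $(W,v)$ is fixed.
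\end{theorem}
\begin{proof}
The proof has three steps.

\smallskip

\noindent {\em Step 1: a family of doublings.} Put $\Gamma = \PB_{2n}$. Let $S^1, \ldots, S^r$ be the distinct composition factors of $W$, and define $I_t$ as before Proposition \ref{propUniversal}. Choose $m$ with $I_1^mW = 0$.

Let $\Delta$ be a small closed disc centred at $t=1$, and let $R$ be the ring of functions holomorphic in a neighbourhood of $\Delta$. It is a principal ideal domain, and a non-zero element of $R$ has finitely many zeros in $\Delta$. The families $S^j_t$ give a homomorphism $R[\Gamma] \to \prod_j \End(S^j) \otimes R$. It is surjective at $t=1$, hence surjective once $\Delta$ is small enough. Let $I$ be its kernel. Let $\mathfrak{h}$ be the left ideal generated by the elements $\gamma - 1$, $\gamma \in H$, and put
\[ \mathbf{W} = R[\Gamma]/(I^m + \mathfrak{h}), \qquad \mathbf{v} = \text{the class of } 1. \]
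The group $\Gamma$ is finitely generated and $R[\Gamma]/I$ is free of finite rank over $R$. So $I$ and its powers are finitely generated left ideals, and $\mathbf{W}$ is a finitely generated $R$-module.

For $t$ in the arc $\Delta \cap U(1)$, the dual of the fibre $\mathbf{W}_t$ is $(\mathcal{O}_{m,t})^H$. Its dimension is independent of $t$ by Proposition \ref{propUniversal} and Lemma \ref{lemHilden}. Therefore $\mathbf{W}$ has no torsion at $t=1$, and after shrinking $\Delta$ it is a free $R$-module. The vector $\mathbf{v}$ is fixed by $H$, and the composition factors of $\mathbf{W}_t$ are among the $S^j_t$. There is a $\Gamma$-linear map $\mathbf{W}_1 \to W$ sending $\mathbf{v}$ to $v$.

\smallskip

\noindent {\em Step 2: a family of algebras.} Let $\mathbf{E} = R[\PB_n \times 1]\,\mathbf{v}$, which is a free $R$-module. By \eqref{eqDiagonal},
\[ (\beta,\bar\gamma)\,\mathbf{v} = (\beta\gamma^{-1},1)\,\mathbf{v} \qquad (\beta,\gamma \in \PB_n). \]
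So the annihilator of $\mathbf{v}$ in $R[\PB_n]$ is a two-sided ideal. This makes $\mathbf{E}$ a quotient algebra of $R[\PB_n]$. It is stable under $\PB_n \times \PB_n$, and $(\beta,\bar\gamma)$ acts by $e \mapsto \beta e\gamma^{-1}$. Each fibre $\mathbf{E}_t$ is a finite-dimensional quotient algebra of $\C[\PB_n]$, whose simple right modules are the duals of its simple left modules. Hence, for an irreducible representation $U$,
\begin{equation}\label{eqLeftRight}
U \text{ occurs in } \mathbf{E}_t \text{ under } \PB_n \times 1 \quad \Longleftrightarrow \quad U^\sharp \text{ occurs in } \mathbf{E}_t \text{ under } 1 \times \PB_n.
\end{equation}
Moreover $\mathbf{E}_1$ surjects onto $\C[\PB_n]\,v$, so $V$ occurs in $\mathbf{E}_1$ under $\PB_n \times 1$.

For all but finitely many $t$ the map $\mathbf{E}_t \to \mathbf{W}_t$ is injective. For such $t$ in the arc, Lemma \ref{lemRestriction} shows that the composition factors of $\mathbf{E}_t$ have the form $A_t \boxtimes B_t$, with $(A,B)$ in a finite list independent of $t$. So there are irreducible representations $A^i,B^i$ such that the composition factors of $\mathbf{E}_t$, with multiplicities, are the $A^i_t \boxtimes B^i_t$ for infinitely many $t$ in the arc. This is an equality of characters whose two sides have values in $R$. It therefore holds on the whole arc, including $t=1$.

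\smallskip

\noindent {\em Step 3: conclusion.} Taking $t=1$ we see that $V$ is one of the $A^i$. So $V_t$ occurs in $\mathbf{E}_t$ for every $t$ in the arc, and by \eqref{eqLeftRight} the representation $(V_t)^\sharp$ is one of the $B^i_t$. Some index $i$ works for infinitely many $t$. Since characters are holomorphic on $\C^\times$, we get $(V_t)^\sharp \cong B^i_t$ for all $t \in U(1)$. The case $t=1$ gives $B^i \cong V^\sharp$. Now \eqref{eqReverse} yields
\[ (V_t)^\sharp \cong (V^\sharp)_t \cong (V_{1/t})^\sharp. \]
Thus $V_t \cong V_{1/t}$, and so $V_{t^2} \cong V$, for all $t \in U(1)$.
\end{proof}

\begin{corollary}\label{coCM}
If the eigenvalues of all $\tau_J$ on $W$ are roots of unity, the character of every irreducible representation doubled by $(W,v)$ takes values in $\Q^{\mathrm{cm}}$.
\end{corollary}
\begin{proof}
The assumption is stable under $\mathrm{Aut}(\C)$, so Lemma \ref{lemFixed} applies.
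\end{proof}

\subsection{Arbitrary eigenvalues}

Fix $n$ and $w$. A {\em spectrum} of a $w$-dimensional representation of $\PB_{2n}$ is a point $y = (y_{J,i})$ of the torus $\mathbb{T} = \prod_J \mathbb{G}_m^w$ such that $y_{J,1}, \ldots, y_{J,w}$ are the eigenvalues of $\tau_J$ for each $J$.

\begin{theorem}\label{thFinite}
For each $y \in \mathbb{T}(k)$, only finitely many irreducible representations of $\PB_n$ over $k$ are doubled by a $w$-dimensional doubling with spectrum $y$. Their characters are algebraic over $\Q(y)$.
\end{theorem}

We need the Galois action on profinite braid groups. Let $G_\Q$ be the absolute Galois group of $\Q$ and let $\lambda : G_\Q \to \widehat{\Z}^\times$ be the cyclotomic character. Then $G_\Q$ acts continuously on the profinite completion of the operad of parenthesized braids. The action fixes all objects and is given by $\lambda$ on $\widehat{\PB}_2 = \widehat{\Z}$ \cite{Dr,Ih,Ho}. Each parenthesization of $m$ letters thus gives an action of $G_\Q$ on $\widehat{\PB}_m$.

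\begin{lemma}\label{lemGalois}
There is a continuous action of $G_\Q$ on $\widehat{\PB}_{2n}$ such that:
\begin{enumerate}[itemsep=0em,topsep=.3em]
\item the subgroup $\widehat{\PB}_n \times 1$ is stable;
\item $\sigma(\tau_J)$ is conjugate to $\tau_J^{\lambda(\sigma)}$ for all $J$;
\item $\sigma(H) \subset f_\sigma \overline{H} f_\sigma^{-1}$, where $\overline{H}$ is the closure of $H$, the element $f_\sigma \in \widehat{\PB}_{2n}$ depends continuously on $\sigma$, and $f_1 = 1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Use a parenthesization in which the first $n$ letters form a bracket. This gives item 1. If a braid $b$ leads to another object of the operad, the two actions correspond through $b$ up to conjugation by an element $f_\sigma$, the ratio of $\sigma(b)$ and $b$. So for items 2 and 3 we may change the object.

If $J$ is a bracket, divided into the brackets $J'$ and $J''$, then $\tau_J$ is the product of $\tau_{J'}$, $\tau_{J''}$ and a cable of the generator of $\PB_2$. These three elements commute, and item 2 follows by induction on $|J|$.

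Now take an object in which all the pairs $\{j,j'\}$ are brackets. Let $N_j \subset \PB_{2n-1}$ be the kernel of forgetting the strand $j$. Then $K_j$ is the image of $N_j \times \PB_2$ under operadic composition at that strand. Since $N_j$ is normally generated by the $\tau_{\{i,j\}}$, its closure is Galois-stable by the previous paragraph. So the closure of each $K_j$ is stable, and hence so is $\overline{H}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thFinite}]
Semisimple representations of $\PB_n$ of dimension at most $w$ are determined by the traces of finitely many elements, so we view them as points of an affine space $\mathbb{A}$. Let $\mathcal{D} \subset \mathbb{A} \times \mathbb{T}$ be the set of pairs $(V,y)$ such that $V$ is irreducible and is doubled by a $w$-dimensional doubling with spectrum $y$. All the groups involved are finitely generated, so this is a first-order condition. By Chevalley's theorem $\mathcal{D}$ is constructible and defined over $\Q$. We must show that its fibres $\mathcal{D}_y$ are finite; the second claim then follows. It is enough to do so over one algebraically closed field of characteristic $0$.

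There is an integer $N$ bounding the cardinality of the finite fibres. So the set $Z$ of those $y$ with $\mathcal{D}_y$ infinite is constructible and defined over $\Q$. If $y$ is a torsion point of $\mathbb{T}$, all complex points of $\mathcal{D}_y$ are algebraic by Corollary \ref{coCM}, so $\mathcal{D}_y$ is finite. Thus $Z$ contains no torsion point.

Suppose that $Z$ is not empty. Choose $y \in Z(\overline{\Q})$ and distinct $V^0, \ldots, V^N \in \mathcal{D}_y(\overline{\Q})$, doubled by doublings $(W^a,v^a)$ over $\overline{\Q}$ with spectrum $y$. For a large prime $\ell$, all these data are defined over the ring of integers $\mathfrak{o}$ of a finite extension $L$ of $\Q_\ell$. The representations then extend continuously to the profinite completions. For $\sigma \in G_\Q$, Lemma \ref{lemGalois} shows that $(W^a \circ \sigma, f_\sigma v^a)$ is a doubling with spectrum $y^{\lambda(\sigma)}$.

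We claim that it doubles $V^a \circ \sigma$ when $\sigma$ is close to $1$. The image $A$ of $L[\PB_n]$ in $\End(W^a)$ is the span of the image of $\widehat{\PB}_n$, so it is unchanged by the twist. Let $e \in A$ be a primitive idempotent belonging to the simple module $V^a$. For a vector $u$, this module is a composition factor of $Au$ if and only if $eAu \neq 0$. This condition is open in $u$, which proves the claim.

The representations $V^a \circ \sigma$ are pairwise non-isomorphic. Hence $y^{\lambda(\sigma)} \in Z$ for all $\sigma$ in an open subgroup of $G_\Q$. The image of this subgroup under $\lambda$ is open, and $\mathfrak{o}^\times$ is the product of a finite group and a pro-$\ell$ group. So there is an integer $d \ge 1$ such that $y^{1+dc} \in Z$ for all $c \in \Z$.

The Zariski closure $C$ of these points is a union of connected components of the algebraic subgroup of $\mathbb{T}$ generated by $y$. In particular torsion points are dense in $C$. The constructible set $Z \cap C$ is dense in $C$, so it contains a non-empty open subset of $C$, and hence a torsion point. This is a contradiction.
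\end{proof}

\section{Braided categories and their deformations}\label{secCategories}

\subsection{The doubling attached to an object with a dual}

\begin{lemma}\label{lemCategory}
Let $\cC$ and $X$ be as in the Introduction. There is a doubling $(W,v)$ with $\dim W = \dim\End(X^{\otimes n})$ such that:
\begin{enumerate}[itemsep=0em,topsep=.3em]
\item every irreducible summand of the restriction to $\PB_n$ of a constituent of $X^{\otimes n}$ is doubled by $(W,v)$;
\item every eigenvalue of every $\tau_J$ on $W$ is a product of at most $n+1$ elements of $\Tw_n(X)^{\pm 1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $\cC$ strict. Let $W = \Hom(\mathbf{1}, X^{\otimes n} \otimes (X^\vee)^{\otimes n})$, with the action $\rho_0$ of $\PB_{2n}$ given by the braiding $c$. Let $v = \coev_{X^{\otimes n}}$ be the nested coevaluation. The map $f \mapsto (f \otimes \id)v$ is an isomorphism $\End(X^{\otimes n}) \to W$.

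By naturality of $c$, the vector $v$ is fixed by the motions in $K_j$ which do not rotate the segment. To deal with the rotations, define $u \in \End(X)$ by
\[ c_{X^\vee,X}\,c_{X,X^\vee}\,\coev_X = (u \otimes \id)\,\coev_X. \]
The full twist acts on $\Hom(\mathbf{1},X \otimes X^\vee) \cong \End(X)$ as multiplication by $u$. So $u$ is invertible and its eigenvalues lie in $\Tw_n(X)$. Let $u_j$ be the operator on $W$ which applies $u$ to the $j$-th copy of $X$. Then $\rho_0(\tau_{\{j,j'\}})v = u_jv$. The $u_j$ commute with each other and, by naturality, with all pure braids. Let $l_j : \PB_{2n} \to \Z$ be the linking number of the strands $j$ and $j'$. We let $\gamma \in \PB_{2n}$ act on $W$ by
\[ \rho_0(\gamma)\,\prod_{j=1}^n u_j^{-l_j(\gamma)}. \]
For this action $v$ is fixed by every $K_j$, so $(W,v)$ is a doubling.

Item 2 is clear from the formula. The $l_j$ vanish on $\PB_n \times 1$, so $k[\PB_n]\,v$ is the regular module over the image of $k[\PB_n]$ in $\End(X^{\otimes n})$. Every simple module over this image is a composition factor of the regular module, which gives item 1.
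\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
By Lemma \ref{lemCategory} and Theorem \ref{thFinite}, the character of a constituent is algebraic over $\Q(\Tw_n(X))$ on pure braids. Hence so are the eigenvalues of pure braids. Every eigenvalue of $\beta$ in $\End(X^{\otimes n})$ occurs on some constituent, and a power of $\beta$ is pure. This proves item 1.

In item 2, the doublings of Lemma \ref{lemCategory} have only finitely many dimensions and spectra. So finitely many irreducible representations of $\PB_n$ occur. Every constituent is a quotient of a representation induced from one of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
By Lemma \ref{lemCategory} and Theorem \ref{thReflection}, the restriction of a constituent to $\PB_n$ is fixed. By Lemma \ref{lemFixed} the constituent itself is fixed, as a local system on $\Conf_n/\mathfrak{S}_n$. If $\Tw_n(X)$ consists of roots of unity, this applies to all conjugates of $\cC$ by $\mathrm{Aut}(\C)$, and item 3 of Lemma \ref{lemFixed} gives the last claim.
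\end{proof}

\subsection{Finite tensor categories}

In a braided finite tensor category in characteristic $0$, the eigenvalues of every double braiding $c_{Y,X}c_{X,Y}$ are roots of unity. In the ribbon case so are those of the twist \cite{Et}. A full twist braid is a product of commuting double braidings, so $\Tw_n(X)$ consists of roots of unity. A doubling is defined over a finitely generated field, which can be embedded in $\C$. So the proof of Theorem \ref{th2} gives, over any $k$:

\begin{corollary}\label{coFinite}
In a braided finite tensor category, the trace of every braid on $\Hom(Y,X^{\otimes n})$ lies in $\Q^{\mathrm{cm}}$. The same holds on $\Ext^i(Y,X^{\otimes n})$ for all $i$.
\end{corollary}

There are continuous families of triangular Hopf algebras of fixed dimension which fall into infinitely many twist-equivalence classes \cite{EG}. Nevertheless:

\begin{corollary}
Fix $N$. As $A$ runs over all quasitriangular Hopf algebras of dimension $N$, only finitely many functions $\beta \mapsto \tr(\beta\,|\,A^{\otimes n})$ on $\bigsqcup_n \Br_n$ occur.
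\end{corollary}
\begin{proof}
The structure constants of such Hopf algebras form an affine variety. Each trace is a regular function on it which takes only algebraic values over $\C$. So it is constant on each of the finitely many connected components.
\end{proof}

\subsection{Davydov--Yetter deformations}

A {\em DY deformation} $\cC_h$ of $\cC$ has the same objects as $\cC$, the Hom spaces $\Hom(X,Y)[[h]]$ and the $k[[h]]$-linear extension of the tensor product. Its associator, and its braiding and twist if present, reduce to those of $\cC$ modulo $h$. The first-order term of the associator is a DY $3$-cocycle. An object with a dual in $\cC$ keeps this dual in $\cC_h$. Indeed the zig-zag composites are invertible modulo $h$, hence invertible, so one can keep the evaluation and correct the coevaluation.

Let $\mathbb{K}$ be an algebraic closure of $k(\!(h)\!)$. Extending scalars turns $\cC_h$ into a $\mathbb{K}$-linear monoidal category with finite-dimensional Hom spaces. Suppose that $\cC \simeq A\text{-mod}$ is a finite tensor category. Then the deformed constraints extend by naturality to $\cC_{\mathbb{K}} = (A \otimes \mathbb{K})\text{-mod}$. Its tensor product is biexact, and every object is the cokernel of a morphism between objects coming from $\cC$. So all objects have duals, and $\cC_{\mathbb{K}}$ is a finite tensor category over $\mathbb{K}$.

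\begin{proof}[Proof of items 1 and 2 of Corollary \ref{co4}]
The trace of a braid on $\Hom(Y,X^{\otimes n})[[h]]$ lies in $k[[h]]$ and reduces to the undeformed trace. It is algebraic over $k$, by Theorem \ref{th1} over $\mathbb{K}$ in case 1 and by Corollary \ref{coFinite} for $\cC_{\mathbb{K}}$ in case 2. Since $k$ is algebraically closed, the trace lies in $k$.
\end{proof}

The categories in \cite{FGS1} need not be braided, but their Drinfeld centers are. Let $\cC$ be a finite tensor category and let $\mathcal{F}$ be the left adjoint of the forgetful functor $\mathcal{Z}(\cC) \to \cC$. The object underlying $\mathcal{F}(X)$ is $Z(X) = \int^U U^\vee \otimes X \otimes U$. So $\Br_n$ acts on
\[ \Hom_{\mathcal{Z}(\cC)}\bigl(\mathcal{F}(Y),\mathcal{F}(X)^{\otimes n}\bigr) = \Hom_\cC\bigl(Y,Z(X)^{\otimes n}\bigr). \]
A DY deformation of $\cC$ does not change the evaluations, so it changes neither the duality functor nor the object $Z(X)$. The half-braiding of $\mathcal{F}(X)$ is built from associators and coevaluations \cite[\S 4.1]{FGS1}. It is therefore defined over $k[[h]]$, and we get a deformation of the above representation. Corollary \ref{coFinite} for $\mathcal{Z}(\cC_{\mathbb{K}})$ gives:

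\begin{corollary}\label{coCenter}
For every DY deformation of a finite tensor category $\cC$, the characters of $\Br_n$ on $\Hom_\cC(Y,Z(X)^{\otimes n})$ do not depend on $h$.
\end{corollary}

\section{Mapping class groups}\label{secMCG}

\subsection{The Kerler--Lyubashenko functor}

A modular category is {\em anomaly-free} if the integral of $\cL$ can be normalized so that both Gauss sums are equal to $1$. In that case there is a braided monoidal functor $\mathcal{J}$ with values in $\cC$, defined on the category of connected relative cobordisms between connected surfaces with one boundary circle \cite{KL}, \cite[Thm.\,1.2]{BD}. The monoidal product of surfaces is the boundary connected sum $\natural$. The functor sends a surface $\Sigma$ of genus $g$ to $\cL^{\otimes g}$, and mapping cylinders give Lyubashenko's action of $\Mod_{g,1}$. We use two consequences.
\begin{enumerate}[label=(\alph*),itemsep=0em]
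\item The handlebody $\Sigma \times [0,1]$, seen as a cobordism from the disc to $\Sigma \,\natural\, \overline{\Sigma}$, is a coevaluation. So its image $v_0 \in \Hom(\mathbf{1},\cL^{\otimes 2g})$ is a coevaluation for $\cL^{\otimes g}$. It is fixed by all mapping classes which extend over the handlebody.
\item Dehn twists act with eigenvalues which are roots of unity. Indeed, up to conjugation and inversion, a separating Dehn twist acts by the ribbon twist of a tensor power of $\cL$. A non-separating one acts by the endomorphism of $\cL = \int^X X^\vee \otimes X$ induced by the ribbon twist of $X$. In both cases \cite{Et} applies.
\end{enumerate}

\subsection{Reduction to braid groups}

Put $n = 2g+2$ and represent $\Sigma$ as a simple threefold cover of a disc $D$, branched at $n$ points. Let $G \subset \Br_n$ be the subgroup of braids which lift to homeomorphisms of $\Sigma$ fixing the boundary pointwise. It has finite index, and the lifting homomorphism $G \to \Mod_{g,1}$ is surjective \cite{MM}. The finite cover of $\Conf_n/\mathfrak{S}_n$ corresponding to $G$ is a Hurwitz space of threefold covers of the line which are totally ramified at infinity. The lifting homomorphism is induced by an algebraic map from this space to the moduli space of curves with a non-zero tangent vector.

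\begin{lemma}\label{lemHurwitz}
Let $\cC$ be anomaly-free and let $G' = G \cap \PB_n$. There is a doubling $(W,v)$, with $W$ unitary at infinity, with the following property. Every simple module over the image of $\C[G']$ in $\End(\cL^{\otimes g})$ occurs in the restriction to $G'$ of a representation doubled by $(W,v)$.
\end{lemma}
\begin{proof}
Place the branched cover and its mirror image side by side. This gives a cover of a larger disc with $2n$ branch points and trivial monodromy along the boundary. Capping two of its three boundary circles gives $\Sigma \,\natural\, \overline{\Sigma}$. The cover extends to the cover $\Sigma \times [0,1]$ of the ball $D \times [0,1]$, which is branched along the $n$ nested cups.

Let $\widetilde{G} \subset \PB_{2n}$ be the finite index subgroup of pure braids which have a lift fixing the three boundary circles pointwise. It contains $G' \times 1$ and acts on $W_0 = \Hom(\mathbf{1},\cL^{\otimes 2g})$. An element of $H \cap \widetilde{G}$ extends to a homeomorphism of the ball which preserves the cups. The complement of the branch points in the disc carries the whole fundamental group of the complement of the cups, so this extension also lifts. By (a), $H \cap \widetilde{G}$ fixes $v_0$. Put
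\[ W = \C[\PB_{2n}] \otimes_{\C[\widetilde{G}]} W_0, \qquad v = \sum_{\gamma \in H/(H \cap \widetilde{G})} \gamma \otimes v_0. \]
Then $(W,v)$ is a doubling. A power of any conjugate of $\tau_J$ lifts to a product of commuting Dehn twists, so $W$ is unitary at infinity by (b).

The projection of $W$ onto the summand $1 \otimes W_0$ is $\widetilde{G}$-linear and sends $v$ to $v_0$. So $\C[G']\,v_0$ is a quotient of $\C[G']\,v \subset \C[\PB_n]\,v$. As $v_0$ is a coevaluation, $\C[G']\,v_0$ is the regular module over the image of $\C[G']$ in $\End(\cL^{\otimes g})$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Assume first that $\cC$ is anomaly-free and let $V$ be a composition factor of $\rho$. It is unitary at infinity on the moduli space by (b). Its restriction to $G'$ is semisimple, since the image of $G'$ in $\Mod_{g,1}$ has finite index. By Lemma \ref{lemHurwitz}, Theorem \ref{thReflection} and Lemma \ref{lemFixed}, this restriction is fixed. By Lemma \ref{lemFixed} again, so is the pullback of $V$ to the Hurwitz space. Thus $V_t \cong V$ as representations of $G$, and hence as representations of $\Mod_{g,1}$. The same applies to the conjugates of $\cC$ by $\mathrm{Aut}(\C)$, which gives the claim about characters.

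In general, let $\cC^{\mathrm{rev}}$ be $\cC$ with the inverse braiding and twist. Gauss sums are multiplicative and are exchanged by reversal, so $\cC \boxtimes \cC^{\mathrm{rev}}$ is anomaly-free. Let $\rho'$ be a non-zero Lyubashenko representation of $\Mod_{g,1}$ for $\cC^{\mathrm{rev}}$. Then $\rho \otimes \rho'$ agrees, up to scalars, with a linear representation $\rho''$ attached to $\cC \boxtimes \cC^{\mathrm{rev}}$. The map $f \mapsto f \otimes \id$ embeds $\End(\rho)$ in $\rho'' \otimes (\rho'')^*$. So the composition factors of $\End(\rho)$ are summands of tensor products of fixed local systems, and Lemma \ref{lemFixed} finishes the proof.
\end{proof}

\begin{proof}[Proof of item 3 of Corollary \ref{co4}]
The coend of $\cC_{\mathbb{K}}$ is $\cL \otimes \mathbb{K}$. Its structure morphisms are defined over $k[[h]]$ and reduce to those of $\cL$. In particular its pairing is non-degenerate, so $\cC_{\mathbb{K}}$ is modular. Its integral can be rescaled so that it is defined over $k[[h]]$ and is non-zero modulo $h$. Lyubashenko's operators are composites of these morphisms. Hence the character of $\End(\rho)$ for $\cC_{\mathbb{K}}$ has values in $k[[h]]$ and reduces to the character for $\cC$. The category $\cC_{\mathbb{K}}$ is defined over a countable subfield of $\mathbb{K}$, which embeds in $\C$. By Theorem \ref{th3} these values are algebraic numbers, so they do not depend on $h$.
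\end{proof}

\section{Examples}\label{secExamples}

\subsection{Bosonization of exterior algebras}

Corollary \ref{co4} cannot be strengthened from characters to representations. Consider $\Lambda\C^2 \rtimes \C[\Z_2]$ as in \cite[\S 6.1]{FGS1}. Its modules are the supermodules over the exterior algebra on two odd primitive generators $x,y$. Let $s$ be the symmetry of super vector spaces and let $r = x \otimes y - y \otimes x$. Then $c_h = s \circ \exp(hr)$ is a braiding, with the associator undeformed, and $c_h^2 = \exp(2hr)$. On the tensor square of the regular module, $c_h^2$ is the identity only for $h=0$. So the braid group representations do change. But pure braids act unipotently, and the composition factors are representations of symmetric groups which do not depend on $h$.

\subsection{Quantum groups}

For a finite-dimensional weight module $X$ over $U_q(\mathfrak{g})$, the set $\Tw_n(X)$ consists of powers of a root of $q$. So the deformation from $U(\mathfrak{g})$ to $U_q(\mathfrak{g})$ moves the twists, as item 1 of Corollary \ref{co4} says it must in order to move a character. For $|q| = 1$, Theorem \ref{th2} applies to all such modules, including the non-semisimple ones at roots of unity.

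The Hopf algebra $\bar U_{\mathbf{i}}(\mathfrak{sl}_2)$ is not quasitriangular. Its category of modules has a three-dimensional space of infinitesimal associators \cite[\S 6.3]{FGS1}. By Corollary \ref{coCenter}, no extension of these to all orders changes the braid characters of the objects $\mathcal{F}(X)$ in the Drinfeld center. The same holds for the class found in \cite[\S 6.4]{FGS1} for the small quantum group $u_q(\mathfrak{sl}_2)$ with $q^3=1$.

\subsection{Duals are necessary}

Consider the irreducible $6$-dimensional representations of $\Br_3/\text{center} \cong \Z_2 * \Z_3$ in which the two generators have eigenvalue multiplicities $(3,3)$ and $(2,2,2)$. They form a family of dimension $18 + 24 - 35 = 7$. The eigenvalues of $\sigma_1$ account for at most $5$ parameters, since their product is a root of unity. So there are continuous families of such representations $V$ in which the eigenvalues of $\sigma_1$ are constant.

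Each $V$ defines a braided category with objects $X^{\otimes m}$ and no non-zero morphisms between different powers. We take for $\End(X^{\otimes m})$ the image of $\C[\Br_m]$ in $\End(V)$ if $m \le 3$, and $0$ if $m \ge 4$. In these categories all full twists have constant eigenvalues, while the constituent $V$ of $X^{\otimes 3}$ varies. Thus the rigidity in Theorem \ref{th1} is a consequence of the existence of duals.

\end{document}
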